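\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\D}{\,\mathrm d}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\Hil}{\mathcal H}
\newcommand{\Oh}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Failure of asymptotic completeness for the Schr\"odinger equation
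with a time-periodic metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
In every dimension $d\ge3$ we construct a smooth time-periodic metric,
Euclidean outside a ball, for which the Schr\"odinger wave operators are
incomplete and the scattering operator is not unitary. Incoming particles
are captured forever with positive probability. The metric has a stable
closed geodesic that undergoes a period doubling and is then moved back,
so that the frequency of a trapped wave doubles in each period. We also
classify the states for an arbitrary smooth, compactly supported,
time-periodic perturbation. The only obstruction to completeness is
unbounded acceleration inside a ball, and it is absent if the metric is
non-trapping at one instant.
\end{abstract}

\tableofcontents

\section{Settings and results}

\subsection{Introduction}

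We study the large time behavior of solutions on $\R_t\times\R^d_x$ to
\begin{equation}\label{eq}
\tfrac{\partial}{\partial t}u=-\I H(t)u,\qquad
H(t)=\tfrac12p_ia_{ij}(t,x)p_j+V(t,x).
\end{equation}
Here $p=-\I\nabla$, and repeated indices are summed. The coefficients are
smooth and periodic in $t$, and outside a ball $H(t)$ coincides with
$K=-\frac12\Delta$.

Fujii--Ito~\cite{FI} determined the spacetime singularities of a solution
to \eqref{eq} from its initial state at the non-trapping points. They
suggested applications to scattering theory, like those obtained by
Gell-Redman--Gomes--Hassell~\cite{GGH} for non-trapping perturbations
with compact support in spacetime. Two questions remain. What does a
time-dependent metric do to the high-frequency waves that it traps, and
does scattering theory survive these waves? For a time-independent $H$
the wave operators are complete whatever the geodesic flow is. For the
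Euclidean metric and a time-periodic potential they are complete by
Yajima~\cite{Y} and Howland~\cite{H}. Thus neither trapping nor periodic
time-dependence does any harm by itself.

Our first main result shows that together they can destroy completeness.
The mechanism is as follows. A stable closed geodesic guides a wave that
has $k$ oscillations along it. We split the geodesic into the boundary of
a M\"obius band, along which the wave has $2k$ oscillations. This curve is
unknotted, so we can move it back onto the original one. For large $k$
the process is adiabatic. Since $k$ doubles in each period, the errors
are summable, and the wave never leaves. The main analytic difficulty is
the splitting, at which the confining well degenerates.

Our second main result holds with arbitrary trapping. It shows that
completeness can fail only through states that stay in a ball while
their energy diverges. By the theorem of Fujii--Ito such states do not
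exist if the metric is non-trapping at one instant. If the driving
pauses during part of the period, then each of them overlaps with a wave
coming from infinity, and this makes the scattering operator of our
example non-unitary.

We now comment on earlier work. Completeness is known to fail for some
singular, wildly oscillating potentials (Pearson~\cite{P}) and for some
non-periodic time-dependent potentials (Yafaev~\cite{Yaf}). We know of no
earlier example with smooth, compactly supported, periodic coefficients.
The geometric description of bound and scattering states for periodic
systems is due to Yajima--Kitada~\cite{YK} and Enss--Veseli\'c~\cite{EV}.
The role of energy growth is discussed in \cite{EV}, and for many-body
systems by Skibsted~\cite{Sk}. For smoothing under non-trapping
conditions see Craig--Kappeler--Strauss~\cite{CKS}, Doi~\cite{D} and
Nakamura~\cite{N}.

The idea of gaining energy exponentially from an adiabatic cycle in which
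the symmetry changes is due to Turaev~\cite{T}. It was developed in
bounded domains by Duca--Joly--Turaev~\cite{DJT1,DJT2}. In our setting
there are no walls, and the smooth metric must both accelerate the wave
and hold it. Our beams are time-dependent versions of the quasimodes on
stable geodesics, see Ralston~\cite{Ra}, and the doubling is modeled on
the Smale--Williams solenoid. For the wave equation, localized periodic
coefficients can cause exponential growth by parametric resonance, see
Colombini--Rauch~\cite{CR}.

\subsection{Assumptions}

\begin{assumption}\label{ass}
The functions $a=(a_{ij})\in C^\infty(\R^{1+d};\R^{d\times d})$ and
$V\in C^\infty(\R^{1+d};\R)$ have the following properties.
\begin{enumerate}
\item The matrix $a(t,x)$ is everywhere symmetric and positive definite.
\item Both $a$ and $V$ are $1$-periodic in $t$.
\item There is $R>0$ such that $a_{ij}=\delta_{ij}$ and $V=0$ for $|x|\ge R$.
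\end{enumerate}
\end{assumption}

This is a special case of the assumption in \cite{FI}. The equation
\eqref{eq} has a unitary propagator $U(t,s)$ on $L^2(\R^d)$, bounded on
each Sobolev space locally uniformly in $(t,s)$. We write $U(t)=U(t,0)$
and call $\U=U(1)$ the \emph{Floquet operator}. Its spectral subspaces are
denoted by $\Hil_{\rm pp}$, $\Hil_{\rm ac}$ and $\Hil_{\rm sc}$. By Cook's
method the wave operators
\[
W_\pm=\mathop{\text{s-lim}}_{t\to\pm\infty}U(t)^*\e^{-\I tK}
\]
exist and are isometric. They satisfy $\U W_\pm=W_\pm\e^{-\I K}$, so that
$\Ran W_\pm\subset\Hil_{\rm ac}$. They are \emph{complete} if
$\Ran W_\pm=\Hil_{\rm ac}$. In that case the scattering operator
$S=W_+^*W_-$ is unitary. We write $\one(\cdots)$ for a sharp cut-off, and
inner products are antilinear in the first entry.

\subsection{The first main result}

\begin{theorem}\label{main1}
Let $d\ge3$. There exists $a$ as in Assumption~\ref{ass}, independent of
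$t$ near $t=0$, such that the following holds. In the assertions 1 and 2,
$V$ is any potential as in Assumption~\ref{ass}, for instance $V=0$.
\begin{enumerate}
\item There is a closed subspace $\mathcal M\perp\Ran W_+$ on which $\U$
is a bilateral shift of infinite multiplicity. In particular
$\Ran W_+\ne\Hil_{\rm ac}$. Every $\psi\in\mathcal M$ satisfies
\[
\lim_{t\to+\infty}\|\one(|x|>R)U(t)\psi\|=0.
\]
\item For any $\epsilon>0$ there is a normalized
$\phi\in C^\infty_{\rm c}(\R^d)$ such that for all $t,s\ge0$
\[
\|\one(|x|>R)U(t)\phi\|\le\epsilon,\qquad
\|U(t)\phi\|_{H^s}\ge c_s2^{st}\quad\text{with }c_s>0.
\]
\item For any $\epsilon>0$ there are $V$ as in Assumption~\ref{ass} and a
normalized $f\in L^2(\R^d)$ such that $\|Sf\|\le\epsilon$.
\end{enumerate}
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item Since $V$ is arbitrary, the assertions 1 and 2 also hold for the
Laplace--Beltrami operator acting on half-densities.
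\item For $d=1$ there is no such example, by Theorem~\ref{main2} below.
We do not settle the case $d=2$, since our construction needs a M\"obius
band. Nor do we claim stability under perturbations of $a$.
\end{enumerate}
\end{remarks}

We prove Theorem~\ref{main1} in Section~\ref{sec3}. The metric is built
in stages, and in each stage it has a circle symmetry near the geodesic.
This reduces the analysis to the transverse problem of
Section~\ref{sec2}.

\subsection{Accelerating states}

We write $c_m\rightsquigarrow0$ as $m\to\pm\infty$ if
$N^{-1}\sum_{m=1}^N|c_{\pm m}|\to0$ as $N\to\infty$.

\begin{definition}
A state $\psi\in L^2(\R^d)$ is \emph{forward/backward accelerating} if,
for some $r>0$ and all $E>0$,
\begin{equation}\label{acc}
\|\one(|x|>r)\U^m\psi\|\rightsquigarrow0,\qquad
\|\one(|p|\le E)\U^m\psi\|\rightsquigarrow0
\end{equation}
as $m\to\pm\infty$, respectively. The sets of these states are denoted by
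$\A_\pm$.
\end{definition}

We call $a(s,\cdot)$ \emph{non-trapping} if $|x|\to\infty$ in both
directions along every Hamiltonian orbit of
$\frac12a_{ij}(s,x)\xi_i\xi_j$ with $\xi\ne0$, the time $s$ being frozen.

\subsection{The second main result}

\begin{theorem}\label{main2}
Let $d\ge1$, and suppose Assumption~\ref{ass}.
\begin{enumerate}
\item For each sign one has the orthogonal decomposition
\[
L^2(\R^d)=\Hil_{\rm pp}\oplus\Ran W_\pm\oplus\A_\pm.
\]
\item If $a(s,\cdot)$ is non-trapping for some $s$, then $\A_\pm=\{0\}$.
Hence $W_\pm$ are complete.
\item If $H(t)$ is independent of $t$ on some open interval, then
$\A_+\cap\A_-=\{0\}$. Hence $\Hil_{\rm sc}=\{0\}$.
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{main2} in Section~\ref{sec4}. The two theorems
together show that capture needs no potential.

\begin{corollary}
Let $a$ be from Theorem~\ref{main1}, and let $V=0$. Then $\|Sf\|<\|f\|$
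for all $f$ outside a closed subspace of infinite codimension.
\end{corollary}

\begin{proof}
By the assertion 1 of Theorem~\ref{main2}, $\|Sf\|=\|f\|$ holds exactly
when $f\perp W_-^*\A_+$. By the assertions 1 and 3, $W_-^*$ is injective
on $\A_+$. This space contains $\mathcal M$, so it has infinite
dimension.
\end{proof}

\section{Transverse motion in high-energy regime}\label{sec2}

This section treats a slowly varying well in $\R^n$, $n\ge2$.
Section~\ref{s21} states the main proposition, Section~\ref{s22} gives an
adiabatic lemma, and Section~\ref{s23} applies it.

\subsection{Admissible wells}\label{s21}

Write $w=(z,w')\in\R\times\R^{n-1}$, and let $e_1,e_2$ be the first two
unit vectors. We call a function \emph{even} if it is even in $w_1$ and
in $w_2$. Let $I$ be a compact interval.

\begin{definition}
Let $F\in C^\infty(I\times\R^n)$ be non-negative, polynomially bounded,
and independent of $t$ near $\partial I$. Let $Z(t)$ be the zero set of
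$F(t,\cdot)$. We call $F$ \emph{admissible} if it is of one of the
following types.
\begin{enumerate}
\item[(A)] Either $Z(t)$ is one point for all $t$, or $F$ is even and
$Z(t)=\{\pm e_1\}$ for all $t$. In addition, with $c>0$,
\[
F\ge c\dist(w,Z(t))^2,\quad|\partial_tF|\le CF^{1/2},\quad
|\partial_t^jF|\le C_j(1+F^{1/2})\ \ (j\ge2).
\]
\item[(B)] For some $\alpha\in C^\infty(I;[0,1])$ and $\beta=\alpha^2$,
one has $F=F_0+|w'|^2$ with
\[
F_0=\tfrac14z^4+\beta z^2\qquad\text{or}\qquad
F_0=\tfrac14(z^2-\beta)^2.
\]
\end{enumerate}
\end{definition}

For both types we have
\begin{equation}\label{lower}
F\ge c\min\bigl\{\dist(w,Z(t))^2,\dist(w,Z(t))^4\bigr\}.
\end{equation}
Let $\mathcal K$ be the even subspace of $L^2(\R^n)$ if $F$ is even, and
let $\mathcal K=L^2(\R^n)$ otherwise. We consider
$h_k(t)=\frac12(-\Delta+k^2F(t,\cdot))$ on $\mathcal K$, and denote its
positive normalized ground state by $g_k(t)$. The domain of $h_k(t)$ does
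not depend on $t$.

\begin{proposition}\label{trans}
Let $F$ be admissible. For large $k$ there exist a smooth function $v_k$
on $I$ with values in the domain of $h_k$, and a smooth real function
$m_k$, with the following properties. One has $v_k(t)=g_k(t)$ whenever
$F$ is stationary near $t$. Uniformly in $t\in I$, and for any fixed
$r>0$, one has $\|v_k\|=\Oh(1)$ and
\begin{align}
\|(\I\partial_t-h_k+m_k)v_k\|&=\Oh(k^{-1/3}),\label{t1}\\
\|\nabla v_k\|+k\|F^{1/2}v_k\|&=\Oh(k^{1/2}),\label{t2}\\
\|v_k\|_{H^1(\{\dist(w,Z(t))>r\})}&=\Oh(k^{-1/2}).\label{t3}
\end{align}
\end{proposition}

\subsection{An adiabatic lemma}\label{s22}

We use the usual adiabatic expansion, see \cite{K,ASY}, to second order
and with a variable gap.

\begin{lemma}\label{adia}
Let $h(t)\ge0$, $t\in I$, be real self-adjoint operators on $\mathcal K$
with a common domain $\mathcal D$, smooth in $t$ as bounded operators
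$\mathcal D\to\mathcal K$. Assume that $E(t)=\inf\sigma(h(t))$ is a simple
eigenvalue, and that for some function $\Gamma(t)\ge1$ and $j=1,2,3$
\begin{equation}\label{hyp}
E\le C_0\Gamma,\quad
\dist(E,\sigma(h)\setminus\{E\})\ge\Gamma/C_0,\quad
\|h^{(j)}(h+\Gamma)^{-1}\|\le C_0\Gamma^{j/2}.
\end{equation}
Let $g(t)$ be a real normalized ground state, smooth in $t$. Then there
are $v\in C^\infty(I;\mathcal D)$ and $m\in C^\infty(I;\R)$ such that
$v=g$ wherever $h$ is locally constant, and
\[
\|v-g\|+\|(\I\partial_t-h+m)v\|\le C\Gamma^{-1/2},\qquad
\|(h-E)v\|\le C\Gamma^{1/2}.
\]
The constant $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Fix $t$ and consider the circle $|\lambda-E|=\Gamma/(2C_0)$. On it
$\|(h+\Gamma)(h-\lambda)^{-1}\|\le C$, and therefore
$\|\partial_t^j(h-\lambda)^{-1}\|\le C\Gamma^{j/2-1}$ for $j\le3$. Let $P$
be the projection onto $g$, and let $Q=(h-E)^{-1}(1-P)$. Up to constant
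factors, $P$, $EP$ and $Q$ are the integrals over this circle of
$(h-\lambda)^{-1}$ times $1$, $\lambda$ and $(\lambda-E)^{-1}$,
respectively. Since $g$ is real, $\langle g,\dot g\rangle=0$ and
$\dot g=\dot Pg$. Thus we obtain in turn, for $j\le3$,
\[
\|P^{(j)}\|+\|g^{(j)}\|\le C\Gamma^{j/2},\quad
|E^{(j)}|\le C\Gamma^{1+j/2},\quad
\|Q^{(j)}\|\le C\Gamma^{j/2-1}.
\]
Set $v_1=\I Q\dot g$, $v_2=\I Q\dot v_1$ and $v=g+v_1+v_2$. Then $v_1$,
$v_2$ and $\dot v_2$ are $\Oh(\Gamma^{-1/2})$, and $\dot v_1=\Oh(1)$. Hence
\[
(h-E)v=\I\dot g+\I(1-P)\dot v_1=\Oh(\Gamma^{1/2}).
\]
Differentiating $\langle g,v_1\rangle=0$ gives $\I P\dot v_1=\mu g$, where
$\mu=\langle\dot g,Q\dot g\rangle$ is real and $\Oh(1)$. With $m=E-\mu$ we
conclude that
\[
(\I\partial_t-h+m)v=\I\dot v_2-\mu(v_1+v_2)=\Oh(\Gamma^{-1/2}).\qedhere
\]
\end{proof}

\subsection{Proof of the main proposition}\label{s23}

We recall the harmonic approximation \cite{Si}. Let $F\ge0$ be smooth,
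polynomially bounded, bounded away from $0$ near infinity, and have
finitely many zeros, all non-degenerate. Then the $j$-th eigenvalue of
$k^{-1}(-\Delta+k^2F)$ converges, as $k\to\infty$, to the $j$-th
eigenvalue of the direct sum of the harmonic oscillators at the zeros.
The proof is uniform for compact families such as those of type (A). For
two symmetric wells the lowest level is double. It has one even and one
odd quasimode, so it contributes only one even eigenvalue.

\begin{proof}[Proof of Proposition~\ref{trans}]
\textit{Step 1.} For type (A) we verify \eqref{hyp} with $h=h_k$ and
$\Gamma=k$. The first two bounds are the harmonic approximation. The
third follows from the bounds on $\partial_t^jF$ and from
$\|kF^{1/2}(h+k)^{-1}\|\le Ck^{-1/2}$.

\smallskip\noindent
\textit{Step 2.} For type (B) we verify \eqref{hyp} with
\[
h=h_k-\tfrac12(n-1)k,\qquad\Gamma=k^{2/3}+k\alpha.
\]
The operator $2h$ is the sum of $-\partial_z^2+k^2F_0$ and an oscillator
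in $w'$ with lowest eigenvalue $0$ and gap at least $2k\ge\Gamma$. Put
$z=k^{-1/3}y$ and $b=k^{2/3}\beta$, so that $\Gamma=k^{2/3}(1+b^{1/2})$.
The operator in $z$ becomes $k^{2/3}$ times
\[
-\partial_y^2+\tfrac14y^4+by^2\qquad\text{or}\qquad
-\partial_y^2+\tfrac14(y^2-b)^2.
\]
On even functions the lowest eigenvalue and the gap above it are both
comparable to $1+b^{1/2}$. For bounded $b$ this holds because the
eigenvalues are positive, simple and continuous in $b$. For large $b$ it
follows from the harmonic approximation, with large parameter $b^{3/2}$,
after rescaling $y$ by $b^{1/2}$. This gives the first two bounds of
\eqref{hyp}.

Next, $|\partial_\beta F_0|\le2F_0^{1/2}$ and $\partial_\beta^2F_0$ is
constant. Since $k^2F_0\le2h$, we have
\[
\|(\partial_\beta h)(h+\Gamma)^{-1}\|\le Ck\Gamma^{-1/2},\qquad
\|(\partial_\beta^2h)(h+\Gamma)^{-1}\|\le Ck^2\Gamma^{-1}.
\]
Thus for $j=1,2,3$ the norms in \eqref{hyp} are at most a constant times
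\[
k|\dot\beta|\Gamma^{-1/2},\qquad
k\Gamma^{-1/2}+k^2\dot\beta^2\Gamma^{-1},\qquad
k\Gamma^{-1/2}+k^2|\dot\beta|\Gamma^{-1},
\]
respectively. These are $\Oh(\Gamma^{j/2})$, because
$k|\dot\beta|\le Ck\alpha\le C\Gamma$ and $k\le\Gamma^{3/2}$.

\smallskip\noindent
\textit{Step 3.} In both cases $k^{2/3}\le\Gamma\le2k$. Lemma~\ref{adia}
gives $v_k$ satisfying \eqref{t1} and $\|(h_k-E_k)v_k\|\le Ck^{1/2}$, where
$E_k=\Oh(k)$ is the lowest eigenvalue of $h_k$. Hence
$\langle v_k,h_kv_k\rangle\le Ck$, which is \eqref{t2}.

Let $\chi$ be a cut-off equal to $0$ for $\dist(w,Z(t))\le r/2$ and to $1$
for $\dist(w,Z(t))\ge r$. On its support $F\ge c>0$ by \eqref{lower}, and
so $\|v_k\nabla\chi\|^2\le Ck^{-1}$ by \eqref{t2}. Integration by parts
gives, for large $k$,
\begin{align*}
\|\nabla(\chi v_k)\|^2+\tfrac c2k^2\|\chi v_k\|^2
&\le2\operatorname{Re}\langle\chi^2v_k,(h_k-E_k)v_k\rangle
+\|v_k\nabla\chi\|^2\\
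&\le Ck^{1/2}\|\chi v_k\|+Ck^{-1}.
\end{align*}
This implies \eqref{t3}.
\end{proof}

\section{The accelerating metric}\label{sec3}

Here we prove Theorem~\ref{main1}. Section~\ref{s31} reduces its first
two assertions to a statement about one period. We construct the metric
in Section~\ref{s32} and verify that statement in Section~\ref{s33}.
Section~\ref{s34} proves the last assertion. We write $u\simeq v+\Oh(r)$
if $\|u-cv\|=\Oh(r)$ for some number $c$ with $|c|=1$.

\subsection{Reduction of the first main result}\label{s31}

\begin{proposition}\label{period}
Let $d\ge3$. There exist $a$ as in Assumption~\ref{ass}, independent of
$t$ near $t=0$, and orthonormal functions
$\phi_k\in C^\infty_{\rm c}(\{|x|<R\})$, $k\in\mathbb N$, such that
$\|\phi_k\|_{H^{-s}}=\Oh(k^{-s})$ for $s\ge0$ and, for any fixed $V$ as in
Assumption~\ref{ass},
\begin{equation}\label{double}
\U\phi_k\simeq\phi_{2k}+\Oh(k^{-1/4}),\qquad
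\sup_{0\le t\le1}\|\one(|x|>R)U(t)\phi_k\|=\Oh(k^{-1/4}).
\end{equation}
\end{proposition}

\begin{proof}[Deduction of the assertions 1 and 2 of Theorem~\ref{main1}]
We adjust the phases of the $\phi_k$ successively along each chain
$j,2j,4j,\dots$ with $j$ odd, so that
$\|\U\phi_k-\phi_{2k}\|\le Ck^{-1/4}$. These errors are summable along
each chain. Hence the limits
\[
\psi_k=\lim_{m\to\infty}\U^{-m}\phi_{2^mk}
\]
exist and are orthonormal, and they satisfy $\U\psi_k=\psi_{2k}$ and
$\|\psi_k-\phi_k\|\le Ck^{-1/4}$. The vectors $\U^m\psi_j$, with
$m\in\mathbb Z$ and $j$ odd, are orthonormal too, since a high power of
$\U$ maps any two of them to two distinct $\psi_k$. On their closed span
$\mathcal M$ the operator $\U$ is a bilateral shift of infinite
multiplicity. In particular $\mathcal M\subset\Hil_{\rm ac}$.

For an integer $m\ge0$ and $t\in[m,m+1]$ we have
$U(t)\psi_k=U(t-m)\psi_{2^mk}$. Thus by \eqref{double}
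\begin{equation}\label{stay}
\|\one(|x|>R)U(t)\psi_k\|\le C(2^mk)^{-1/4}.
\end{equation}
The limit in the assertion 1 follows by density. Free solutions leave
every ball, so for $\psi\in\mathcal M$ and $f\in L^2$
\[
\langle W_+f,\psi\rangle
=\lim_{t\to\infty}\langle\e^{-\I tK}f,U(t)\psi\rangle=0.
\]

For the assertion 2 take $\phi=\phi_k$ with $k$ large. The first bound
follows from \eqref{stay}. Moreover
\[
\tfrac12\le|\langle\phi_{2^mk},\U^m\phi\rangle|
\le C_s(2^mk)^{-s}\|\U^m\phi\|_{H^s}.
\]
This is the second bound at integer times. It extends to all times
because $U(t)^{-1}$ is uniformly bounded on $H^s$ for $t\in[0,1]$.
\end{proof}

\subsection{Construction of the metric}\label{s32}

Let $n=d-1$ and $\T=\R/2\pi\mathbb Z$. Let $\e^{\theta J}$ be the rotation
by the angle $\theta$ in the $(w_1,w_2)$-plane of $\R^n$. We use the
charts
\begin{align*}
\Phi(\theta,w)&=((3+w_1)\cos\theta,(3+w_1)\sin\theta,w_2,\dots,w_n),
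&&w_1>-3,\\
\Phi_2(\theta,w)&=\Phi(2\theta,\e^{\theta J}w),&&|w|<2.
\end{align*}
The first is an embedding. The second is a double covering of its image,
with deck transformation
\begin{equation}\label{deck}
(\theta,w)\mapsto(\theta+\pi,\e^{\pi J}w).
\end{equation}

\begin{lemma}\label{knot}
There exist a compactly supported diffeomorphism $G$ of $\R^d$ and a
smooth map $O\colon\T\to\mathrm O(n)$ such that
$G(\Phi(\theta,w))=\Phi_2(\theta,e_1+O(\theta)w)$ for small $|w|$.
\end{lemma}

\begin{proof}
The curve $\Phi_2(\cdot,e_1)$ is a $(2,1)$-torus knot in $\R^3$, which is
trivial. As a parametrized curve it is therefore isotopic to
$\Phi(\cdot,0)$. The isotopy extension theorem gives a compactly supported
diffeomorphism $G_1$ with $G_1(\Phi(\theta,0))=\Phi_2(\theta,e_1)$. Now
$G_1(\Phi(\theta,w))$ and $\Phi_2(\theta,e_1+w)$ are two tubular
neighborhoods of one curve. By the uniqueness of tubular neighborhoods,
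they agree near the curve up to a compactly supported diffeomorphism and
an orthogonal bundle map. See \cite[Chapters 4 and 8]{Hi} for both
theorems.
\end{proof}

Fix $L$ so large that $G$ is the identity near $\Phi(\T\times\{Le_2\})$.
Fix an even $\chi_0\in C^\infty_{\rm c}((-1,1);[0,1])$ equal to $1$ near
$0$. Fix an even $F_*\in C^\infty(\R)$ which is positive off $\pm1$,
equals $(|z|-1)^2$ near $\pm1$, and equals $\frac14(z^2-1)^2$ for
$|z|\ge2$.

We divide $[0,1]$ into eight equal intervals, called \emph{stages}. On
each of them let $s=s(t)$ increase smoothly from $0$ to $1$ and be
constant near the ends. In each stage we choose a chart $\Psi$, with dual
variables $(\eta,\zeta)$, and prescribe on its image
\begin{equation}\label{symbol}
\tilde a_{ij}\xi_i\xi_j
=\bigl(c(t)+F(t,w)\bigr)\bigl(\eta+A(t,\theta)w\cdot\zeta\bigr)^2+|\zeta|^2.
\end{equation}
The data are as follows, with $\tilde w=w-(1-s)Le_2$ in the last line.
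\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|l|c}
&\Psi&c&F&A\\\hline
1&\Phi&1&4|w|^2&\frac s2J\\
2&\Phi_2&\frac14&\frac14(1-(1-s)\chi_0(z))z^4+z^2+|w'|^2&0\\
3&\Phi_2&\frac14&\frac14z^4+(1-s)^2z^2+|w'|^2&0\\
4&\Phi_2&\frac14&\frac14(z^2-s^2)^2+|w'|^2&0\\
5&\Phi_2&\frac14&\frac14(1-s)(z^2-1)^2+sF_*(z)+|w'|^2&0\\
6&G\circ\Phi&\frac14&|w|^2&(s-1)O^{-1}O'\\
7&G\circ\Phi&\frac14&|w-sLe_2|^2&0\\
8&\Phi&\frac{1+3s}4&(1+3s\chi_0(|\tilde w|))|\tilde w|^2&0
\end{array}
\]
The matrices $A$ are skew-symmetric. Each $F$ is admissible, of type (B)
in the stages 3 and 4 and of type (A) otherwise. In the stages 2--5, $F$
is even. Hence \eqref{symbol} is invariant under \eqref{deck} and
descends to the image of $\Phi_2$.

Let $\gamma_t=\Psi(\T\times Z(t))$. This curve splits in the stage 4, and
returns to its initial position in the stages 7 and 8. We claim that
consecutive stages give the same $\tilde a$ near $\gamma_t$ at their
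common end point. Inside the groups 2--5 and 6--7 this is evident, and the
other cases are as follows.
\begin{itemize}
\item From 1 to 2: the field $\partial_\theta$ of the chart $\Phi_2$ is
$2(\partial_\theta+\frac12Jw\cdot\partial_w)$ in the chart $\Phi$, while
$|w|$ and $|\zeta|$ are unchanged.
\item From 5 to 6: by Lemma~\ref{knot} the field $\partial_\theta$ of the
chart $\Phi_2$ is $\partial_\theta-O^{-1}O'w\cdot\partial_w$ in the chart
$G\circ\Phi$. Moreover $|w-e_1|$ becomes $|w|$, and $|\zeta|$ is unchanged.
\item From 7 to 8: the two charts agree near $w=Le_2$.
\item From 8 to 1: near $w=0$ both symbols are
$(1+4|w|^2)\eta^2+|\zeta|^2$.
\end{itemize}

Thus $\tilde a$ is smooth and positive definite on a neighborhood of the
compact set $\{(t,x);\,x\in\gamma_t\}\subset(\R/\mathbb Z)\times\R^d$. Take
a cut-off $\vartheta$ with values in $[0,1]$, compactly supported in this
neighborhood and equal to $1$ near the set. We may take it independent of
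$t$ and invariant under rotations in the $(x_1,x_2)$-plane for
$|t|\le t_0$, where $t_0>0$ is so small that $\tilde a$ is stationary
there. We define
\[
a_{ij}=\vartheta\tilde a_{ij}+(1-\vartheta)\delta_{ij},
\]
and take $R\ge6$ such that $\vartheta$ is supported in $\{|x|<R\}$.
Finally, we define $\phi_k$ by
\[
\phi_k(\Phi(\theta,w))
=N_k(3+w_1)^{-1/2}\e^{\I k\theta}\chi_0(|w|)\e^{-k|w|^2},
\]
with a normalizing constant $N_k>0$. These functions are supported in a
fixed ball and satisfy $(x_1p_2-x_2p_1)\phi_k=k\phi_k$. Hence they are
orthonormal, and $\|\phi_k\|_{H^{-s}}=\Oh(k^{-s})$.

\subsection{Proof of the main proposition}\label{s33}

\begin{proof}[Proof of Proposition~\ref{period}]
\textit{Step 1.} Fix a stage. Let $l=k$ in the stage 1, and $l=2k$ in the
others. Put $\rho=|\det\Psi'|$, and represent a function $u$ by
$\rho^{1/2}u\circ\Psi$. Near $\T\times Z(t)$ the operator $H(t)$ is then
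represented by
\[
H^\flat+q,\qquad
H^\flat=-\tfrac12X(c+F)X-\tfrac12\Delta_w,\quad
X=\partial_\theta+Aw\cdot\partial_w,
\]
where $q(t,\theta,w)$ is smooth and real. Indeed $X$ is divergence-free,
and two real symmetric second order operators with the same principal
symbol differ by a real function.

Take a smooth cut-off $\chi(t,w)$ equal to $1$ near $Z(t)$ and supported
where this representation is valid. We take it radial in the stages 1 and
6, and even in the stages 2--5. With $v_l$ from Proposition~\ref{trans} set
\[
u_0=\e^{\I l\theta}\chi v_l.
\]
In the stages 1 and 6 both $F$ and $v_l=g_l$ are radial, and in the
others $A=0$. So in all cases $Xu_0=\I lu_0$ and
$H^\flat u_0=\e^{\I l\theta}(\frac12cl^2+h_l)(\chi v_l)$. By \eqref{t1} and
\eqref{t3}
\begin{equation}\label{u0}
(H^\flat-\I\partial_t)u_0=(\tfrac12cl^2+m_l)u_0+\Oh(l^{-1/3})
\quad\text{in }L^2.
\end{equation}

\smallskip\noindent
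\textit{Step 2.} We remove $q$ by a phase. Let $\bar q(t,w)$ be the mean of
$q$ in $\theta$, and let $\sigma$ be the solution to
$c\,\partial_\theta\sigma=q-\bar q$ with mean zero. By \eqref{u0} and
\eqref{t2}
\[
\e^{\I\sigma/l}(H^\flat+q-\I\partial_t)\e^{-\I\sigma/l}u_0
=\bigl(\tfrac12cl^2+m_l+q-(c+F)X\sigma\bigr)u_0+\Oh(l^{-1/3}).
\]
For $w\in Z(t)$ we have $F=0$ and $Aw=0$, so that
$q-(c+F)X\sigma=\bar q(t,w)$. If $Z(t)$ has two points, this value is the
same at both, since $q$ is invariant under \eqref{deck}. Call it
$q_0(t)$. Then
\[
q-(c+F)X\sigma=q_0(t)+\Oh(\dist(w,Z(t))).
\]
By \eqref{lower} and \eqref{t2}
\[
\|\dist(w,Z(t))u_0\|^2\le C\|F^{1/2}v_l\|\|v_l\|\le Cl^{-1/2}.
\]

Let $\Lambda$ be a real primitive of $\frac12cl^2+m_l+q_0$, and let
$N\in\{1,2\}$ be the number of sheets of $\Psi$. Define $u$ by
\[
\rho^{1/2}u\circ\Psi=(N/2\pi)^{1/2}\e^{-\I\Lambda-\I\sigma/l}u_0.
\]
For $\Psi=\Phi_2$ the right-hand side is invariant under \eqref{deck},
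since $l$ is an even integer, $\chi v_l$ is an even function, and $\sigma$
inherits the invariance of $q$. Hence $u$ is a well-defined function on
$\R^d$. It is supported in $\{|x|<R\}$, and throughout the stage
\begin{equation}\label{approx}
\|(\I\partial_t-H(t))u\|=\Oh(k^{-1/4}).
\end{equation}

\smallskip\noindent
\textit{Step 3.} We match the stages. At the end points $v_l=g_l$. The
factor $\e^{-\I\sigma/l}$ and the choice of $\chi$ change $u$ only by
$\Oh(k^{-1/2})$. Inside the group 2--5 the chart and $g_l$ are the same on
both sides, so there is nothing more to check.

At every other end point $F=\omega^2|w-b|^2$ near each of its zeros $b$,
with $\omega\in\{1,2\}$. The sum over $b$ of the Gaussians
$\e^{-l\omega|w-b|^2/2}$ is then a quasimode for the lowest level, with
error $\Oh(l^{-\infty})$. By the spectral gap its normalization equals
$g_l+\Oh(l^{-\infty})$. At all these end points $l\omega/2=k$, except at
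the end of the stage 8, where $l\omega/2=2k$.

From the stage 1 to 2, the factor $\e^{\I k\theta}$ becomes
$\e^{2\I k\theta}$ and the Gaussian is unchanged, while $\rho$ and $N$ both
double. From the stage 5 to 6, the change of coordinates preserves
$\theta$, $\rho$ and the distance to the zero. The factor $N^{1/2}$ then
cancels the weight $2^{-1/2}$ of each of the two Gaussians. From 6 to 7
and from 7 to 8 the charts agree near the curve.

Therefore consecutive approximate solutions agree up to a constant phase
and $\Oh(k^{-1/2})$. In the same sense the first starts at $\phi_k$, and
the last ends at $\phi_{2k}$. Duhamel's formula and \eqref{approx} now give
\eqref{double}.
\end{proof}

\subsection{Capture of an incoming wave}\label{s34}

We load the beam $\phi_k$ by a short resonant pulse, as in a Rabi
transition. In this subsection we use the chart $\Phi$, and all constants
are independent of $k$ and $l$.

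\begin{proof}[Proof of the assertion 3 of Theorem~\ref{main1}]
\textit{Step 1.} Let $H_0$ and $\U_0$ be $H(0)$ and $\U$ for $V=0$. For
$|t|\le t_0$ our metric differs from the Euclidean one only in the
coefficient of $\eta^2$, which is independent of $\theta$ and equals
$1+4|w|^2$ near $w=0$. Thus $H_0=K$ on functions independent of $\theta$.
Moreover, for some real $E_l$ and for $l\ge k$, $|j|\le2$,
\begin{equation}\label{modes}
\begin{split}
H_0\phi_l&=E_l\phi_l+\Oh(l^{-1/2}),\\
H_0\e^{\I jk\theta}\phi_l
&=(E_l+jkl+\tfrac12j^2k^2)\e^{\I jk\theta}\phi_l+\Oh(k).
\end{split}
\end{equation}
The first line holds since $q$ is now independent of $\theta$, and the
second since $\||w|^2\phi_l\|=\Oh(l^{-1})$.

Let $k$ be large, and put $\tau=k^{-3/2}$. Fix a real
$\nu_0\in C^\infty_{\rm c}((-1,0))$ with integral $\pi/2$, and put
$\nu(t)=\tau^{-1}\nu_0(t/\tau)$. Fix a real
$\chi_1\in C^\infty_{\rm c}(\{|w|<2\})$ equal to $1$ for $|w|\le1$. Let $V$
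be the periodic extension of
\[
V=2\nu(t)\chi_1(w)\cos(k\theta-\tfrac12k^2t),\qquad-1\le t\le0.
\]
On $[-\tau,0]$ the functions
$u_j=\e^{-\I t(E_l+jk^2/2)}\e^{\I jk\theta}\phi_l$ satisfy
$Vu_j=\nu(u_{j+1}+u_{j-1})$. Up to the errors in \eqref{modes} they also
satisfy
\[
(H_0-\I\partial_t)u_j=d_ju_j,\qquad d_j=jk\bigl(l+\tfrac12(j-1)k\bigr).
\]

If $l\ge2k$, then $|d_{\pm1}|\ge kl/2$. The function
$u_0-\nu(u_1/d_1+u_{-1}/d_{-1})$ solves \eqref{eq} on $[-\tau,0]$ with an
error $\Oh(l^{-1/2}+\tau^{-2}(kl)^{-1})$. Hence
\begin{equation}\label{pass}
U(0,-\tau)\phi_l\simeq\phi_l+\Oh(l^{-1/2})\quad\text{for }l\ge2k.
\end{equation}
If $l=k$, then $d_0=d_{-1}=0$ and $d_1=d_{-2}=k^2$. With
$\varphi(t)=\int_{-\tau}^t\nu$, the function
\[
\cos\varphi\,(u_{-1}-k^{-2}\nu u_{-2})-\I\sin\varphi\,(u_0-k^{-2}\nu u_1)
\]
solves \eqref{eq} with an error $\Oh(k+\tau^{-2}k^{-2})=\Oh(k)$. Hence
\begin{equation}\label{load}
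U(0,-\tau)f_0\simeq\phi_k+\Oh(k^{-1/2}),\qquad
f_0:=\e^{-\I k\theta}\phi_k.
\end{equation}

\smallskip\noindent
\textit{Step 2.} We consider the future. We have
$\U=U(0,-\tau)\e^{\I\tau H_0}\U_0$. By \eqref{double} for $V=0$,
\eqref{modes} and \eqref{pass}, it follows that
$\U\phi_l\simeq\phi_{2l}+\Oh(l^{-1/4})$ for $l\ge k$. Thus
$\U^m\phi_k\simeq\phi_{2^mk}+\Oh(k^{-1/4})$ uniformly in $m\ge0$. Since
free solutions leave every ball, $\|W_+^*\phi_k\|=\Oh(k^{-1/4})$.

\smallskip\noindent
\textit{Step 3.} We consider the past. Let $f=\e^{-\I\tau K}f_0$. The
function $f_0$ is independent of $\theta$, so $\e^{-\I tK}f$ solves
\eqref{eq} exactly on $[-t_0,-\tau]$. Moreover $f_0$ is supported in a
fixed ball, and $\|f_0\|_{L^1}=\Oh(k^{-n/4})=\Oh(k^{-1/2})$. The explicit
free kernel gives
\[
|\partial_x^\alpha\e^{-\I tK}f|\le Ck^{-1/2}|t|^{-d/2}
\quad\text{for }t\le-t_0,\ |x|\le R,\ |\alpha|\le2.
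\]
We have $d\ge3$, and the integral of $\|V(t)\|_{L^\infty}$ over a period
is bounded in $k$. Therefore
\[
\int_{-\infty}^{-\tau}\|(H(t)-K)\e^{-\I tK}f\|\D t=\Oh(k^{-1/2}).
\]
With \eqref{load} this gives $W_-f\simeq\phi_k+\Oh(k^{-1/2})$. By Step 2 we
obtain $\|Sf\|=\Oh(k^{-1/4})$, and it remains to take $k$ large.
\end{proof}

\section{Scattering with arbitrary trapping}\label{sec4}

Here we prove Theorem~\ref{main2}. The decomposition comes from the
method of Enss~\cite{E}, cf.\ \cite{EV,YK}, which we apply with no upper
energy cut-off. For the last assertion we show that a state which
radiates neither in the past nor in the future has bounded energy.
Section~\ref{s41} contains the lemmas, and Section~\ref{s42} the proof.

\subsection{Preliminaries}\label{s41}

\subsubsection{Outgoing and incoming parts}

\begin{lemma}\label{enss}
Let $\epsilon>0$, and let $g\in C^\infty(\R^d;[0,1])$ equal $0$ for
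$|\xi|\le\epsilon$ and $1$ for $|\xi|\ge2\epsilon$. There are bounded
operators $P_\pm$ such that $P_++P_-=g(p)\one(|x|>4R)$, the operators
$(W_\pm-1)P_\pm$ are compact, and $P_\mp^*\e^{-\I tK}\to0$ strongly as
$t\to\pm\infty$.
\end{lemma}

\begin{proof}
By a partition of unity on the sphere write $g=\sum_jg_j$, a finite sum,
where $g_j$ is supported within the angle $\pi/6$ of a unit vector
$\omega_j$. Set
\[
P_\pm=\sum_jg_j(p)\one(|x|>4R,\ \pm x\cdot\omega_j>0).
\]
The strong convergence holds because $\e^{-\I tK}g_j(p)f$ is
asymptotically supported where $x/t\in\supp g_j$.

Let $|x|\le R$, $|y|>4R$, $\pm y\cdot\omega_j>0$, $\xi\in\supp g_j$ and
$\pm t\ge0$. Then $|x-y-t\xi|\ge\frac14(|y|+|t\xi|)$. In the kernel of
$(H(t)-K)\e^{-\I tK}P_\pm$, each integration by parts in $\xi$ therefore
gains a factor $|\xi|^{-1}(|y|+|t\xi|)^{-1}$. So this kernel is
$\Oh((|y|+|t|)^{-\infty})$, and it is supported in $|x|\le R$. Its
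Hilbert--Schmidt norm is integrable over $\pm t\ge0$, and Cook's formula
gives the compactness.
\end{proof}

\subsubsection{States without radiation}

Let $d\ge2$ and $\mathcal N=(\Ran W_++\Ran W_-)^\perp$. This space is
invariant under $\U^{\pm1}$. We begin with a time-dependent form of
Rellich's uniqueness theorem.

\begin{lemma}\label{rellich}
Let $\psi\in\mathcal N$, let $b\in\mathcal S(\R)$ be supported in
$[1,\infty)$, and put $\check b(t)=(2\pi)^{-1}\int\e^{\I tE}b(E)\D E$. Then
$\int\check b(t)U(t)\psi\D t$ vanishes for $|x|>R$.
\end{lemma}

\begin{proof}
By approximation we may assume that $b$ has compact support. It suffices
to test against $\varphi=\varphi_0(|x|)Y(x/|x|)$, where
$\varphi_0\in C^\infty_{\rm c}((R,\infty))$ and $Y$ is a spherical harmonic.
For $E>0$ the radial ordinary differential equation gives a solution
$y_E$ to $(E-K)y_E=\varphi$ which vanishes near $\{|x|\le R\}$ and is
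smooth in $E$. For large $|x|$ we have
\[
y_E=c_+(E)h_E^++c_-(E)h_E^-.
\]
Here $h^\pm_E$ are the Hankel solutions with angular part $Y$ and phases
$\e^{\pm\I\sqrt{2E}|x|}$, normalized so that $j_E=h_E^++h_E^-$ is regular at
the origin. Set
\[
y(t)=\int\e^{-\I tE}\,\overline{b(E)}\,y_E\D E,\qquad
f_\pm=\int\overline{b(E)}\,c_\pm(E)j_E\D E.
\]
Integration by parts in $E$ shows that these are Schwartz functions of
$x$. For large $|x|$ the difference $y_E-c_\pm j_E$ is a multiple of
$h_E^\mp$. The same integration by parts thus gives
\[
y(t)-\e^{-\I tK}f_\pm=\Oh((|t|+|x|)^{-\infty})\quad\text{for }\pm t\ge1.
\]
Since $y$ vanishes near $\{|x|\le R\}$, we have
$(\I\partial_t-H(t))y=2\pi\overline{\check b(t)}\varphi$. Integrating the
derivative of $\langle y(t),U(t)\psi\rangle$ over $\R$, we obtain
\[
2\pi\I\int\check b(t)\langle\varphi,U(t)\psi\rangle\D t
=\langle W_+f_+,\psi\rangle-\langle W_-f_-,\psi\rangle=0.\qedhere
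\]
\end{proof}

Next we carry this information into the ball by a Gaussian transform in
time, in the spirit of Robbiano~\cite{Ro}. We use interior propagation of
smallness \cite[Section 5]{ARRV}. Let $P$ be a real second order elliptic
operator in divergence form, with smooth coefficients and a smooth
potential, on a neighborhood of the closure of a bounded connected open
set $\Omega$. Let $\Omega_0,\Omega_1\Subset\Omega$ be non-empty and open.
Then there are $C>0$ and $\kappa\in(0,1)$ such that $Pv=0$ implies
\begin{equation}\label{small}
\|v\|_{L^2(\Omega_1)}
\le C\|v\|_{L^2(\Omega_0)}^\kappa\|v\|_{L^2(\Omega)}^{1-\kappa}.
\end{equation}

\begin{lemma}\label{bound}
Assume $H(t)=H_0$ for $|t|\le t_0$, where $t_0>0$. Then
$\|\psi\|_{H^2}\le C\|\psi\|$ for all $\psi\in\mathcal N$.
\end{lemma}

\begin{proof}
Let $\|\psi\|=1$ and $\lambda\ge4$, and put
$\psi_\lambda=\e^{-(H_0-\lambda)^2/(2\lambda)}\psi$.

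\smallskip\noindent
\textit{Step 1.} For $z\in\mathbb C$ with $|z|\le r$ consider
\[
b(E)=\e^{-\I zE-(E-\lambda)^2/(2\lambda)},\qquad
\check b(t)=(\lambda/2\pi)^{1/2}\e^{\I\lambda(t-z)-\lambda(t-z)^2/2}.
\]
If $r\in(0,\frac12)$ is small in terms of $t_0$, then
$\|\check b\|_{L^1(|t|>t_0)}=\Oh(\e^{-c\lambda})$ for some $c>0$. Hence
\[
\e^{-\I zH_0}\psi_\lambda=\int\check b(t)\e^{-\I tH_0}\psi\D t
=\int\check b(t)U(t)\psi\D t+\Oh(\e^{-c\lambda}).
\]
By a fixed cut-off we split $b$ into a part supported in $[1,\infty)$ and
a part supported in $(-\infty,2]$. Lemma~\ref{rellich} applies to the
first part. The second is $\Oh(\e^{-c\lambda})$ in $\mathcal S(\R)$. Thus
$\e^{-\I zH_0}\psi_\lambda=\Oh(\e^{-c\lambda})$ in $L^2(|x|>R)$, uniformly
for $|z|\le r$. Cauchy's estimates give
\begin{equation}\label{cauchy}
\|H_0^j\psi_\lambda\|_{L^2(|x|>R)}\le Cj!\,r^{-j}\e^{-c\lambda}
\quad\text{for all }j\ge0.
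\end{equation}

\smallskip\noindent
\textit{Step 2.} The function
\[
v(y,x)=\sum_{j\ge0}\frac{y^{2j}}{(2j)!}(H_0^j\psi_\lambda)(x)
\]
solves the elliptic equation $(-\partial_y^2+H_0)v=0$. For $|y|\le2$ the
spectral theorem gives $\|v(y)\|\le C\e^{C\sqrt\lambda}$, and \eqref{cauchy}
gives $\|v(y)\|_{L^2(|x|>R)}\le C\e^{-c\lambda}$. We apply \eqref{small} with
$\Omega=(-2,2)\times\{|x|<R+3\}$, $\Omega_1=(-1,1)\times\{|x|<R+2\}$ and
$\Omega_0=\Omega_1\cap\{|x|>R\}$. Interior elliptic estimates then bound
$\psi_\lambda=v(0)$ on $\{|x|<R+1\}$. Together with \eqref{cauchy} we
obtain $\|\psi_\lambda\|\le C\e^{-c'\lambda}$ with $c'>0$. Consequently
\[
\|\one(\lambda\le H_0\le\lambda+1)\psi\|\le C\e^{-c'\lambda}.
\]
Since $H_0$ is bounded below and has domain $H^2$, the assertion follows.
\end{proof}

\subsection{Proof of the second main result}\label{s42}

We write $\psi^m=\U^m\psi$. By Wiener's theorem,
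\begin{equation}\label{wiener}
\|B\psi^m\|\rightsquigarrow0
\quad\text{if $B$ is compact and }\psi\perp\Hil_{\rm pp}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main2}]
\textit{1.} We treat the upper sign, the other being symmetric. Let
$\psi\in\A_+$. The first condition of \eqref{acc} and the local decay of
free solutions give $\psi\perp\Ran W_+$. If $f$ is an eigenvector of $\U$,
then
\[
|\langle f,\psi\rangle|=|\langle f,\psi^m\rangle|
\le\|\one(|p|>E)f\|\|\psi\|+\|f\|\|\one(|p|\le E)\psi^m\|.
\]
Averaging in $m$ and letting $E\to\infty$, we obtain
$\psi\perp\Hil_{\rm pp}$.

Conversely, let $\psi\perp\Hil_{\rm pp}\oplus\Ran W_+$. With $P_\pm$ from
Lemma~\ref{enss} we have
\[
P_\pm^*\psi^m=P_\pm^*(1-W_\pm^*)\psi^m+P_\pm^*\e^{-\I mK}W_\pm^*\psi.
\]
The first term is covered by \eqref{wiener}. The second vanishes for the
upper sign, and tends to $0$ as $m\to+\infty$ for the lower sign. Hence
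\begin{equation}\label{far}
\|\one(|x|>4R)g(p)\psi^m\|\rightsquigarrow0.
\end{equation}
It remains to remove $g(p)$. If $\hat f$ is supported in
$\{|\xi|\le2\epsilon\}$ and $\epsilon\le1$, then
\[
\|(\U^*-1)f\|\le\int_0^1\|H(t)f\|\D t\le C\epsilon^{1/2}\|f\|.
\]
Thus $\|(1-g(p))(\U-1)\|\le C\epsilon^{1/2}$. Since $\psi$ lies in the
closure of $\Ran(\U-1)$, it follows that
$\sup_m\|(1-g(p))\psi^m\|\to0$ as $\epsilon\to0$. So \eqref{far} implies
the first condition of \eqref{acc} with $r=4R$. The second then follows
from \eqref{wiener}, since $\one(|p|\le E)\one(|x|\le4R)$ is compact.

\smallskip\noindent
\textit{2.} The operator $U(s)$ maps $\Hil_{\rm pp}$ and $\Ran W_\pm$ to
their counterparts for the initial time $s$. By the assertion 1 it does
the same for $\A_\pm$. So we may assume $s=0$, and then $a(1,\cdot)$ is
non-trapping.

We use the following consequence of \cite[Propositions 1.7, 1.11 and
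Theorem 1.12]{FI}. If $\e^{-\I tK}\phi$ is smooth for $t>0$, and all
directions over a point $(t,y)$ with $t>0$ are backward non-trapping, then
the solution $U(\cdot)\phi$ has no quasi-homogeneous wave front set over a
neighborhood of $(t,y)$. It is therefore smooth there.

This applies to every compactly supported $\phi\in L^2$, and gives
$\U\phi\in C^\infty(\R^d)$. For $\chi\in C^\infty_{\rm c}(\R^d;[0,1])$ the
closed graph theorem then shows that $\chi\U\chi$ is bounded from $L^2$ to
$H^1$. Hence it is compact on $L^2$. Let $\psi\in\A_\pm$, and let $\chi=1$
on the ball in \eqref{acc}. By \eqref{acc} and \eqref{wiener}
\[
\|\psi\|\le\|(1-\chi)\psi^{m+1}\|+\|\chi\U\chi\psi^m\|
+\|(1-\chi)\psi^m\|\rightsquigarrow0,
\]
so that $\psi=0$.

\smallskip\noindent
\textit{3.} For $d=1$ every metric is non-trapping, so let $d\ge2$. As
above we may assume that the interval contains $0$. If
$\psi\in\A_+\cap\A_-$, then $\psi^m\in\mathcal N$ for all $m$. By
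Lemma~\ref{bound} the $\psi^m$ are bounded in $H^2$. This contradicts the
second condition of \eqref{acc} unless $\psi=0$. Finally,
$\Hil_{\rm sc}\subset\A_+\cap\A_-$ by the assertion 1.
\end{proof}

\end{document}
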